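\documentclass[12pt,a4paper]{article}
\usepackage{latexsym,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}

\newcommand{\F}{\mathbb F}
\newcommand{\cU}{\mathcal U}
\newcommand{\PP}{{\bf P}}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{Thin matrices and superlinear lower bounds on the monotone
complexity of quadratic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We construct an explicit quadratic Boolean function of $2N$
variables (a disjunction of products $x_ay_b$) whose monotone
circuit complexity is at least $N^{5/4-o(1)}$. To our knowledge,
only linear lower bounds were known for explicit quadratic
functions. The same method gives the bound
$\Omega(N^{6/5}\log^{-6}N)$ for the quadratic function of an
explicit circulant matrix without all-ones $2\times2$ submatrices.
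It follows that negations can reduce the complexity of a quadratic
function by a polynomial factor.
\end{abstract}

\section{Introduction}

The {\it quadratic function} of a Boolean matrix $M=(m_{a,b})$ is
$$ F_M(x,y)=\bigvee_{m_{a,b}=1} x_a y_b. $$
It decides whether a given set of rows and a given set of columns
have a one in their intersection. We write $L(f)$ for the {\it
monotone complexity}\footnote{The least number of gates in a circuit
that computes $f$ from its variables by two-input disjunctions and
conjunctions. Depth and fan-out are not restricted.} of a function
$f$.

A matrix is {\it $k$-free} (thin) when none of its $k\times k$
submatrices consists entirely of ones. An $N\times N$ matrix is {\it
circulant} when $m_{a,b}$ depends only on $(a+b)\bmod N$. We call a
sequence of $N\times N$ matrices {\it explicit} if its members can
be written down in time polynomial in $N$.

Thin matrices are a classical source of lower bounds for operators
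with many outputs. Nechiporuk~\cite{Ne} and Mehlhorn~\cite{Me}
showed that the system of Boolean sums
$\bigvee_{b:\,m_{a,b}=1}y_b$ with a dense thin matrix has large
monotone complexity. Grinchuk and Sergeev~\cite{GS} found such
matrices among the circulants and deduced the bound
$\Omega(N^2\log^{-6}N)$ for Boolean convolution.

The quadratic function is the single-output counterpart of a system
of Boolean sums:
\begin{equation}\label{star}
F_M=\bigvee_a \Bigl(x_a\wedge\bigvee_{b:\,m_{a,b}=1}y_b\Bigr).
\end{equation}
However, a circuit for $F_M$ need not compute the inner sums, so the
above bounds do not carry over. The approximation
method~\cite{Ra,AB} meets an obstacle as well. In its usual form it
makes the errors at disjunctions negligible and counts conjunctions,
while by~(\ref{star}) $N$ conjunctions suffice for every $N\times N$
matrix.

The monotone complexity of quadratic functions has been studied
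since the thesis of Bloniarz~\cite{Bl};
see~\cite{LW,AM,J06,KPS}. Counting shows that
$L(F_M)=\Omega(N^2/\log N)$ for almost all $M$. For explicit
matrices, superlinear bounds are known for formulae and for circuits
with a single level of conjunctions (see~\cite{AM,J06,J12}).
Jukna~\cite{J06} proved that the latter restriction can raise the
complexity from linear to almost quadratic. For unrestricted
monotone circuits, we know of no earlier superlinear bound for an
explicit matrix. Nor do we know of one for circulant matrices, which
are too few for the counting argument.

In this paper we obtain such bounds. For all sufficiently large $N$
we prove:

--- $L(F_M)\ge N^{5/4-O(1/\log\log N)}$ for an explicit $N\times N$
matrix $M$;

--- $L(F_C)=\Omega(N^{6/5}\log^{-6}N)$ for an explicit $2$-free
circulant $N\times N$ matrix~$C$.

Over a complete basis, the function $F_C$ has circuits of size
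$O(N\log^3N)$. Thus the monotone and the general complexity of a
quadratic function can differ by a factor $N^{1/5-o(1)}$.

The proof counts gates of both kinds. We run the circuit on random
rejected inputs and examine it from the viewpoint of one column of
the matrix. The main lemma is a zero--one law: for all but a few
columns, a given gate looks either almost like the constant $0$ or
almost like the constant $1$. In a small circuit, some column
therefore sees very few gates that behave otherwise. We show that so
few gates cannot account for all the ones in that column.

Several ingredients have known prototypes. The use of sunflowers is
due to Razborov~\cite{Ra}, and their probabilistic form to
Rossman~\cite{Ro}. The deletion of small sets of inputs resembles
Haken's bottleneck counting~\cite{Ha}, and the final induction is in
the spirit of the fusion method~\cite{Wi}. The matrices are built
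from the parabola construction of Sidon sets~\cite{ET} and from norm
graphs~\cite{KRS,ARS}.

\section{Some properties of ``tests''}

Let $M$ have the set of rows $A$ and the set of columns $B$. A row
$a$ is {\it incident} to a column $b$ if $m_{a,b}=1$.

A {\it test system} for $M$ consists of a finite set $P$ of {\it
points} and of subsets $S_a\subseteq P$ ($a\in A$) and
$W_b\subseteq P$ ($b\in B$). They must satisfy the following
conditions, in which $\ell,d,\kappa,r,D$ are positive integers and
$\lambda,w\ge1$ are real.

\medskip

$(i)$ $|W_b|=\ell$ for all $b$, and $|S_a|<\ell/8$ for all $a$. If
$a$ is incident to $b$, then $S_a\subseteq W_b$.

$(ii)$ Every column $b$ has at least $d$ incident rows. A subset of
$W_b$ with at most $\ell/4$ points contains $S_a$ for at most
$\kappa$ of these rows.

$(iii)$ The sets $W_b$ of any two distinct columns have at most
$\lambda$ common points. The sets $W_b$ of any $r$ distinct columns
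have at most $w$ common points.

$(iv)$ For some field $\mathbb K$ there are maps
$\varphi:P\to\mathbb K^D$ and $\psi:B\to\mathbb K^D$ such that
$i\in W_b$ if and only if $\sum_{j=1}^D\varphi_j(i)\psi_j(b)=0$.

$(v)$ We have $w<\ell$, $r\le100\tau$ and $k^2\lambda\le\ell$, where
$$ \nu=|A|+|B|+|P|,\qquad \tau=\lceil6\log_2\nu\rceil,\qquad
k=50(2\tau)^D. $$

\medskip

Condition $(iii)$ says that the matrix of the relation $i\in W_b$ is
thin. Note that $k\ge100$ and $\nu>\ell\ge10^4$. We fix a test
system until the end of Section~4, and put
$\varepsilon=2^{1-\tau}$.

A {\it test} is a subset $U\subseteq P$. We identify it with the
following assignment to the variables:
$$ x_a=1 \iff U\cap S_a\ne\emptyset, \qquad\quad
   y_b=1 \iff U\cap W_b=\emptyset. $$
By $(i)$, the variables of an incident row and column are never both
equal to~$1$. Hence $F_M(U)=0$ for every test $U$.

All probabilities refer to the random test that contains each point
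independently with probability $1/\ell$.

Let $\star$ be a symbol outside $P$. The {\it cells} of a column $b$
are the following sets of tests:
$$ C(b,\star)=\{U\mid U\cap W_b=\emptyset\},\qquad
   C(b,i)=\{U\mid U\cap W_b=\{i\}\},\quad i\in W_b. $$
Since $(1-1/\ell)^\ell\ge1/4$ and $(1-1/\ell)^{\ell-1}>1/3$, every
cell has probability greater than $1/(3\ell)$. The number of cells
is at most $|B|(\ell+1)\le\nu^2$.

The first lemma turns ``almost always'' into ``always'' at the price
of discarding a few tests.

\begin{lemma}\label{clean}
Let $G$ be a family of at most $\nu^2$ Boolean functions of the
variables $x_a,y_b$. There is a set of tests $\cU$ that meets every
cell and has the following property. For each $g\in G$ and each cell
$C$, the set $\{U\in C\cap\cU\mid g(U)=0\}$ is either empty or has
probability at least $\varepsilon$.
\end{lemma}

\begin{proof}
Start with the set $\cU$ of all tests. While the indicated set is
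nonempty and has probability less than $\varepsilon$ for some pair
$(g,C)$, delete it from $\cU$. Each pair is used at most once. So
the deleted tests have total probability at most
$\nu^4\varepsilon\le2/\nu^2<1/(3\ell)$, and no cell is deleted
entirely.
\end{proof}

The second lemma extracts an approximate sunflower from any $k$
columns.

\begin{lemma}\label{sun}
Any set of $k$ columns has a subset $O$ with $|O|\ge100\tau$ such
that each point lies either in all the sets $W_b$, $b\in O$, or in
fewer than $|O|/(2\tau)$ of them.
\end{lemma}

\begin{proof}
All the vectors $\psi(b)$ are nonzero. Indeed, $\psi(b)=0$ would
mean $W_b=P$, which contradicts $(iii)$ because $\lambda<\ell$.

Initially, let $O$ consist of all the given columns. If a point $i$
violates the requirement, replace $O$ by $\{b\in O\mid i\in W_b\}$.
This retains at least a $1/(2\tau)$ fraction of $O$. By $(iv)$, the
new vectors $\psi(b)$ are all orthogonal to $\varphi(i)$, whereas
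some old one was not. Thus the dimension of the span of $\psi(O)$
decreases. The process stops after at most $D-1$ steps, and then
$|O|\ge k(2\tau)^{1-D}=100\tau$.
\end{proof}

\section{The behaviour of a function on the cells of a column}

Fix a family $G$ and a set $\cU$ as in Lemma~\ref{clean}. For
$g\in G$ and a column $b$, define
$$ H_b(g)=\bigl\{\,i\in W_b\cup\{\star\} \bigm| g(U)=1
\text{ for all } U\in C(b,i)\cap\cU \,\bigr\}. $$
We say that, for the column $b$, the function $g$ is

--- {\it light}, if $\star\notin H_b(g)$ and $|H_b(g)|<\ell/8$;

--- {\it heavy}, if $\star\in H_b(g)$ and
$|W_b\setminus H_b(g)|\le w$;

--- {\it exceptional}, if it is neither light nor heavy.

The next lemma is the zero--one law announced in the introduction.

\begin{lemma}\label{law}
Every function $g\in G$ is exceptional for fewer than $k$ columns.
\end{lemma}

\begin{proof}
Suppose that $g$ is exceptional for $k$ columns, and choose a subset
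$O$ of them by Lemma~\ref{sun}. Put $Z=\bigcap_{b\in O}W_b$. Since
$|O|\ge100\tau\ge r$, we have $|Z|\le w$.

Let $T$ be the set of points outside $Z$ that lie in at least two of
the sets $W_b$, $b\in O$. For $b\in O$, put
$V_b=W_b\setminus(Z\cup T)$. The sets $V_b$ are pairwise disjoint.
By $(iii)$ and $(v)$,
$$ |T|\le\binom k2\lambda\le\frac\ell2,\qquad
   |W_b\setminus V_b|\le k\lambda\le\frac\ell{16}. $$

For $b\in O$, define an event $E_b$ that depends only on
$U\cap V_b$. If $\star\in H_b(g)$, it is the event
$U\cap V_b=\emptyset$, whose probability is at least $1/4$.
Otherwise, it is the event that $U\cap V_b=\{i\}$ for some
$i\in H_b(g)$. In this case $|H_b(g)|\ge\ell/8$, because $g$ is not
light, and hence
$$ \PP(E_b)\ge\frac{|H_b(g)\cap V_b|}{\ell}
\left(1-\frac1\ell\right)^{\ell-1}>\frac1{16}\cdot\frac13>\frac1{50}. $$

Call a test $U$ {\it good} if there is a column $b\in O$ such that
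$U\cap T\cap W_b=\emptyset$ and $E_b$ holds. We estimate the
probability that $U$ is not good. First,
$$ \PP(|U\cap T|\ge\tau)\le\binom{|T|}{\tau}\ell^{-\tau}\le2^{-\tau}. $$
Now fix the set $U\cap T$ and assume that it has fewer than $\tau$
points. By the choice of $O$, these points meet at most $|O|/2$ of
the sets $W_b$, $b\in O$. So at least $50\tau$ columns $b\in O$
satisfy $U\cap T\cap W_b=\emptyset$. Their events $E_b$ are
independent of each other and of $U\cap T$. All of them fail with
probability at most $(1-1/50)^{50\tau}<2^{-\tau}$. Altogether, $U$
is not good with probability less than $\varepsilon$.

Let $U\in\cU$ be a good test with $U\cap Z=\emptyset$, and let $b$
be a column that makes it good. Then $U\cap W_b=U\cap V_b$. By the
definition of $E_b$, the test $U$ lies in a cell $C(b,i)$ with
$i\in H_b(g)$. Therefore $g(U)=1$. We have proved that
\begin{equation}\label{small}
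\PP\bigl(U\in\cU,\;\; U\cap Z=\emptyset,\;\; g(U)=0\bigr)<\varepsilon.
\end{equation}

Take any $b\in O$ and any $i\in(W_b\setminus Z)\cup\{\star\}$. Since
$Z\subseteq W_b$, every test in $C(b,i)$ is disjoint from $Z$. By
(\ref{small}) and Lemma~\ref{clean}, the function $g$ has no zeros
in $C(b,i)\cap\cU$. Thus
$H_b(g)\supseteq(W_b\setminus Z)\cup\{\star\}$. This means that $g$
is heavy for~$b$, a contradiction.
\end{proof}

\section{Monotone complexity of quadratic functions}

\begin{theorem}\label{main}
If a matrix $M$ has a test system, then
$$ L(F_M)\ge\frac{|B|}{3k}\,
\min\left\{\frac{\ell}{8w},\;\frac{d-\kappa}{2\kappa}\right\}. $$
\end{theorem}

\begin{proof}
Take a minimal monotone circuit for $F_M$. It has at most $2|A||B|$
gates, and so at most $\nu^2$ nodes (inputs and gates). Let $G$ be
the family of functions computed at the nodes, and choose $\cU$ by
Lemma~\ref{clean}. We use the same letter for a node and for its
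function.

Call a gate {\it special} for a column if the gate itself or one of
its two predecessors is exceptional for that column. By
Lemma~\ref{law}, each gate is special for fewer than $3k$ columns.
Hence there is a column $b$ whose number $m$ of special gates
satisfies
$$ m\le 3k\,L(F_M)/|B|. $$
Fix this column. From now on, the words light, heavy, exceptional
and special refer to $b$, and we write $H(g)$ for $H_b(g)$. It
suffices to refute the assumption
\begin{equation}\label{few}
mw<\ell/8,\qquad (2m+1)\kappa<d.
\end{equation}

Let $R$ be the union of the sets $W_b\setminus H(g)$ over all heavy
special gates~$g$. Then $|R|\le mw<\ell/8$. Consider the set $R$
together with the sets $R\cup H(g')$, where $g'$ is a light
predecessor of a special gate. These are at most $2m+1$ subsets of
$W_b$, each with fewer than $\ell/4$ points. By $(ii)$ and
(\ref{few}), there is a row $a$ incident to $b$ such that $S_a$ is
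contained in none of them.

Let $e$ be the assignment in which $x_a=y_b=1$ and all other
variables are zero. We prove the following for every node $g$ with
$g(e)=1$:
$$ \begin{cases}
\star\in H(g), & \text{if $g$ is exceptional},\\
S_a\setminus R\subseteq H(g), & \text{if $g$ is light or heavy}.
\end{cases} \eqno(*) $$
We use induction along the circuit.

The only inputs with $g(e)=1$ are $x_a$ and $y_b$. As
$S_a\subseteq W_b$ and every cell meets $\cU$, we have $H(x_a)=S_a$
and $H(y_b)=\{\star\}$. So $x_a$ is light by $(i)$, and $y_b$ is
exceptional because $w<\ell$. Both satisfy $(*)$.

Now let $g$ be a gate with $g(e)=1$. Call its predecessor $g'$ {\it
active} if $g'(e)=1$. A disjunction has at least one active
predecessor, and both predecessors of a conjunction are active. By
the definition of $H$,
$$ H(g_1\vee g_2)\supseteq H(g_1)\cup H(g_2),\qquad
   H(g_1\wedge g_2)=H(g_1)\cap H(g_2). $$
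Consequently, for either kind of gate,
\begin{equation}\label{pass}
H(g)\supseteq\bigcap_{g'\text{ active}}H(g').
\end{equation}
Consider two cases.

Case A. The gate $g$ is not special. Then neither $g$ nor its
predecessors are exceptional. By induction,
$S_a\setminus R\subseteq H(g')$ for every active $g'$. By
(\ref{pass}), the same inclusion holds for $g$.

Case B. The gate $g$ is special. An active predecessor $g'$ cannot
be light: by induction we would have $S_a\subseteq R\cup H(g')$,
contrary to the choice of $a$. So $g'$ is heavy or exceptional, and
$\star\in H(g')$, by definition in the first case and by induction
in the second. Now (\ref{pass}) gives $\star\in H(g)$. In
particular, $g$ is not light. If $g$ is exceptional, we are done. If
$g$ is heavy, then $W_b\setminus R\subseteq H(g)$ by the definition
of $R$. This completes the proof of $(*)$.

Finally, apply $(*)$ to the output of the circuit. We have
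$F_M(e)=1$. On the other hand, $F_M$ vanishes on all tests and every
cell meets $\cU$, so $H(F_M)=\emptyset$. Thus the output is light,
and $(*)$ yields $S_a\subseteq R$. This contradicts the choice
of~$a$.
\end{proof}

\section{Two explicit matrices}

In both constructions the points carry a coordinate $t$. Fixing $t$
amounts to evaluating polynomials at $t$, which maps the matrix into
a much smaller thin matrix. Condition $(ii)$ will follow from a
simple count.

\begin{lemma}\label{cover}
If $\kappa$ sets have $\kappa$ points each, and any two of them
share at most one point, then their union has more than $\kappa^2/2$
points.
\end{lemma}

\begin{proof}
The union has at least $\kappa^2-\binom\kappa2$ points.
\end{proof}

\begin{theorem}\label{circ}
For all sufficiently large $N$, there is an explicit $2$-free
circulant $N\times N$ matrix $C$ with
$L(F_C)=\Omega(N^{6/5}\log^{-6}N)$.
\end{theorem}

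\begin{proof}
Choose a prime $q$ with $N^{1/5}/4\le q\le N^{1/5}/2$. With a vector
$v=(v_0,\ldots,v_4)\in\mathbb Z^5$ associate a residue and two
polynomials over $\F_q$:
$$ \iota(v)=\sum_{j=0}^4v_j(2q)^j \bmod N,\qquad
v^{(1)}=v_0+v_1t,\qquad v^{(2)}=v_2+v_3t+v_4t^2. $$
Since $(2q)^5\le N$,
\begin{equation}\label{inj}
\iota(v)=0 \text{ and } \max_j|v_j|<2q \quad\Longrightarrow\quad v=0.
\end{equation}
Put
$$ \Sigma=\bigl\{v\in\{0,\ldots,q-1\}^5 \bigm|
v^{(2)}=(v^{(1)})^2\bigr\}. $$
A vector $v\in\Sigma$ is determined by the polynomial $v^{(1)}$,
which is arbitrary of degree at most $1$. So $|\Sigma|=q^2$. Define
$C=(c_{i,j})$ by setting $c_{i,j}=1$ if and only if
$(i+j)\bmod N\in\iota(\Sigma)$.

Suppose that $C$ has an all-ones $2\times2$ submatrix. By
(\ref{inj}), it gives an equality $u+u'=v+v'$ of vectors from
$\Sigma$ with $u\notin\{v,v'\}$. The pairs of polynomials
$\{u^{(1)},u'^{(1)}\}$ and $\{v^{(1)},v'^{(1)}\}$ then have equal
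sums and equal sums of squares. As $q$ is odd, they also have equal
products, so $(u^{(1)}-v^{(1)})(u^{(1)}-v'^{(1)})=0$. This is a
contradiction. Hence $C$ is $2$-free.

Let $A=\{-q+1,\ldots,q-1\}^5$ and $B=\{0,\ldots,q-1\}^5$, and let
$M$ be the submatrix of $C$ with rows $\iota(a)$, $a\in A$, and
columns $\iota(b)$, $b\in B$. By~(\ref{inj}), $\iota$ is injective
on $A$ and on $B$, and $a$ is incident to $b$ exactly when
$a+b\in\Sigma$. Substituting zeros for the other variables shows
that $L(F_C)\ge L(F_M)$.

Define a test system for $M$ by $P=\F_q^3$ and
\begin{align*}
S_a&=\bigl\{(t,\,a^{(1)}(t),\,a^{(2)}(t))\bigm| t\in\F_q\bigr\},\\
W_b&=\bigl\{(t,\xi,\eta)\bigm|
\eta+b^{(2)}(t)=(\xi+b^{(1)}(t))^2\bigr\}.
\end{align*}
We verify the conditions.

$(i)$ Here $\ell=q^2$ and $|S_a|=q$. If $a+b\in\Sigma$, then
$S_a\subseteq W_b$.

$(ii)$ The rows incident to $b$ are $v-b$, $v\in\Sigma$, so $d=q^2$.
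Their polynomials $a^{(1)}$ are distinct and have degree at most
$1$. Hence their sets $S_a$ pairwise share at most one point. By
Lemma~\ref{cover}, we can take $\kappa=q$.

$(iii)$ Let $b\ne b'$. The equality
$(b^{(1)}(t),b^{(2)}(t))=(b'^{(1)}(t),b'^{(2)}(t))$ holds for at
most two values of $t$, each of which contributes $q$ common points.
For any other $t$, the difference of the equations of $W_b$ and
$W_{b'}$ is a linear equation in $\xi$ with at most one solution. So
we can take $r=2$ and $\lambda=w=3q$.

$(iv)$ Write $b^{(2)}-(b^{(1)})^2=e_0+e_1t+e_2t^2$. We can take
$D=6$ and
$$ \varphi(t,\xi,\eta)=(\eta-\xi^2,\,-2\xi,\,-2\xi t,\,1,\,t,\,t^2),
\qquad \psi(b)=(1,\,b_0,\,b_1,\,e_0,\,e_1,\,e_2). $$

$(v)$ We have $\tau=\Theta(\log q)$ and $k=O(\log^6q)$, so the
inequalities hold for large $q$.

Theorem~\ref{main} now gives
$L(F_M)=\Omega(q^5\cdot q/\log^6q)=\Omega(N^{6/5}\log^{-6}N)$.
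\end{proof}

The matrix $M$ above has order $\Theta(q^5)$, and the gain over the
linear bound is about $q$. To obtain nearly the same gain with order
$q^4$, we replace the parabola by a norm graph. We need the
following result.

\begin{theorem}[Koll\'ar, R\'onyai, Szab\'o~\cite{KRS}]\label{krs}
Let $\alpha_{i,j}$ and $\gamma_j$, $1\le i,j\le s$, be elements of a
field, with $\alpha_{i,j}\ne\alpha_{i,j'}$ whenever $j\ne j'$. Then
the system
$$ \prod_{i=1}^s(z_i-\alpha_{i,j})=\gamma_j,\qquad 1\le j\le s, $$
has at most $s!$ solutions $(z_1,\ldots,z_s)$ in that field.
\end{theorem}

Let $p$ be a prime and $q=p^s$. The {\it norm}
$\Nm(z)=\prod_{i=0}^{s-1}z^{p^i}$ is a multiplicative map
$\F_q\to\F_p$. It takes every nonzero value $(q-1)/(p-1)$ times.
Putting $z_i=z^{p^{i-1}}$ in Theorem~\ref{krs}, we obtain its usual
consequence.

\begin{lemma}\label{norm}
If $\delta_1,\ldots,\delta_s\in\F_q$ are distinct and
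$\gamma_1,\ldots,\gamma_s\in\F_p$, then at most $s!$ elements
$z\in\F_q$ satisfy $\Nm(z+\delta_j)=\gamma_j$ for all $j$. \qed
\end{lemma}

\begin{theorem}\label{best}
For all sufficiently large $N$, there is an explicit $N\times N$
matrix $M$ with $L(F_M)\ge N^{5/4-O(1/\log\log N)}$.
\end{theorem}

\begin{proof}
Put $s=\lfloor\frac14\log_2\log_2N\rfloor$. Choose a prime $p$ with
$N^{1/(4s)}/2\le p\le N^{1/(4s)}$, and let $q=p^s$. Then
\begin{equation}\label{par}
N/\log_2N\le q^4\le N,\qquad \log p=\Theta(\log N/\log\log N).
\end{equation}
Split $\F_q$ into two parts $I$ and $J$ with $|I|=(q+1)/2$ and
$|J|=(q-1)/2$.

The rows of $M$ are the pairs $a=(X,\alpha)$, where $X\in\F_q[t]$
has degree at most~$2$ and $\alpha\in J$. The columns are pairs
$b=(Y,\beta)$ of the same kind. A row is incident to a column if and
only if
\begin{equation}\label{edge}
X+Y=c\,(t-\alpha)(t-\beta)\quad\text{for some } c\in\F_q
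\text{ with } \Nm(c)=1.
\end{equation}
The order of this matrix is $q^3(q-1)/2\le N$. At the end we pad it
with zero rows and columns, which does not change $F_M$. The prime,
the field and all the entries can be found in time polynomial in
$N$.

Let $P=I\times\F_q\times(\F_p\setminus\{0\})$ and
\begin{align*}
S_a&=\bigl\{(t,\,X(t),\,\Nm(t-\alpha))\bigm| t\in I\bigr\},\\
W_b&=\bigl\{(t,\xi,\eta)\in P\bigm|
\Nm(\xi+Y(t))=\eta\,\Nm(t-\beta)\bigr\}.
\end{align*}
The values $t-\alpha$ and $t-\beta$ are nonzero here, because $I$
and $J$ are disjoint. We verify the conditions.

$(i)$ Each pair $(t,\xi)$ with $\xi\ne-Y(t)$ extends to exactly one
point of $W_b$, and the other pairs extend to none. So
$\ell=|I|(q-1)$, while $|S_a|=|I|$. Taking norms in~(\ref{edge})
shows that $S_a\subseteq W_b$ for an incident row and column.

$(ii)$ The rows incident to $b$ correspond bijectively to the pairs
$(c,\alpha)$ in~(\ref{edge}). Hence $d=(q-1)^2/(2(p-1))$. For two
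distinct such rows,
$$ X-X'=(t-\beta)\bigl(c(t-\alpha)-c'(t-\alpha')\bigr). $$
The second factor is a nonzero polynomial of degree at most $1$. So
$X-X'$ has at most one root in $I$, and the two sets $S_a$ share at
most one point. Since $|I|^2/2>\ell/4$, Lemma~\ref{cover} allows us
to take $\kappa=|I|$.

$(iii)$ Consider two distinct columns $(Y,\beta)$ and $(Y',\beta')$.
If $Y=Y'$, then a common point satisfies
$\Nm\bigl((t-\beta)/(t-\beta')\bigr)=1$. The fraction is an
injective function of $t$, so there are at most $(q-1)/(p-1)$ such
values of $t$. They give at most $(q-1)^2/(p-1)\le2\ell/(p-1)$
common points.

If $Y\ne Y'$, then $Y(t)=Y'(t)$ for at most two values of $t$. These
give at most $2(q-1)\le\ell/(p-1)$ common points. For any other $t$,
a common point satisfies
$$ \Nm\left(\frac{\xi+Y(t)}{\xi+Y'(t)}\right)=
   \Nm\left(\frac{t-\beta}{t-\beta'}\right). $$
The fraction on the left is an injective function of $\xi$, so there
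are at most $(q-1)/(p-1)$ solutions $\xi$. Summing over $t$ gives at
most $\ell/(p-1)$ further points. Thus we can take
$\lambda=2\ell/(p-1)$.

Next, put $r=s^2$. Among $r$ distinct columns there are either $s$
columns with distinct polynomials, or $s$ columns with the same
polynomial.

In the first case, the values $Y_1(t),\ldots,Y_s(t)$ are distinct
for all but at most $s^2$ values of $t$. When they are distinct,
Lemma~\ref{norm} leaves at most $s!$ values of $\xi$ for each
$\eta$. So there are at most $s^2q+s!\,pq$ common points.

In the second case, $\beta_1,\ldots,\beta_s$ are distinct, and a
common point satisfies $\Nm(t-\beta_1)=\ldots=\Nm(t-\beta_s)$. For
each value of this norm, Lemma~\ref{norm} leaves at most $s!$ values
of $t$. So there are at most $s!\,pq$ common points. In both cases
we can take $w=2\,s!\,pq$.

$(iv)$ Write $Y=Y_0+Y_1t+Y_2t^2$. The equation of $W_b$ reads
$$ \prod_{i=0}^{s-1}\Bigl(\xi^{p^i}+Y_0^{p^i}+Y_1^{p^i}t^{p^i}
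+Y_2^{p^i}t^{2p^i}\Bigr)
-\eta\prod_{i=0}^{s-1}\Bigl(t^{p^i}-\beta^{p^i}\Bigr)=0. $$
After expansion, the left side has $4^s+2^s$ terms. Each is a
function of the point times a function of the column. So the
condition holds over $\F_q$ with $D=4^s+2^s\le2\sqrt{\log_2N}$.

$(v)$ We have $\tau=\Theta(\log N)$ and
$\log k=O(\sqrt{\log N}\,\log\log N)$. By (\ref{par}), for large $N$
we get $2k^2\le p-1$, which means $k^2\lambda\le\ell$. Also,
$r=s^2\le100\tau$ and $s!\le p$. Hence $w\le2p^2q<\ell$, since
$s\ge3$ for large $N$.

Finally, $|B|=\Omega(q^4)$, $\ell/w=\Omega(q/p^2)$,
$(d-\kappa)/\kappa=\Omega(q/p)$ and $k\le p$. Theorem~\ref{main} and
(\ref{par}) give
$$ L(F_M)=\Omega(q^5/p^3)\ge N^{5/4-O(1/\log\log N)}. \qedhere $$
\end{proof}

\section{Corollaries}

The quadratic function of a circulant matrix is easy to compute when
negations are allowed. Write the vectors $x$ and $y$ as integers,
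allotting $\lceil\log_2(N+1)\rceil$ bits to each coordinate. The
blocks of the product of these integers are the sums
$\sum_{i+j=n}x_iy_j$. The function is the disjunction of the bits in
the appropriate blocks. With Sch\"onhage--Strassen
multiplication~\cite{SS}, this takes $O(N\log^3N)$ gates. Hence
Theorem~\ref{circ} implies

\begin{corol}
There is an explicit quadratic function of $2N$ variables whose
monotone complexity exceeds its complexity over the basis
$\{\vee,\wedge,\neg\}$ by a factor $\Omega(N^{1/5}\log^{-9}N)$.
\end{corol}

Interchanging disjunctions and conjunctions in a circuit for $F_M$
gives a circuit for $\bigwedge_{m_{a,b}=1}(x_a\vee y_b)$, and
conversely. So Theorem~\ref{best} yields

\begin{corol}
There is an explicit monotone $2$-CNF in $2N$ variables of monotone
complexity at least $N^{5/4-o(1)}$. In other words, this many gates
are needed to recognize the vertex covers of a fixed explicit
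bipartite graph.
\end{corol}

The exponent $5/4$ is still far from the exponent $2$ of almost all
matrices, and a larger one would need other tests. Indeed, apart
from a trivial bound on the size of the circuit, the proof of
Theorem~\ref{main} uses only that the circuit accepts the
assignments of weight two accepted by $F_M$ and rejects all tests.
The function
$$ \bigvee_a\Bigl(x_a\wedge\bigwedge_{i\in S_a}\;
\bigvee_{b:\,i\in W_b}y_b\Bigr) $$
has both properties. For the test system of Theorem~\ref{best}, it
can be computed with $O(q^5)=O(N^{5/4})$ gates: to obtain the inner
sums, first group the columns, for each $t$, by the value of
$(Y(t),\Nm(t-\beta))$. Thus the bound is essentially exact for these
tests.

Lower bounds for a certain other type of quadratic functions would
imply exponential lower bounds for general circuits~\cite{J06}. Our
argument relies on rejected inputs of large weight and has no such
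consequence.

\end{document}
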